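# Hall plateaux and ground-state localization for weakly interacting electrons in a random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice fermions in an i.i.d. random potential, with the chemical potential in an interval of one-particle localization. We add a weak, deterministic, translation-invariant interaction. For all such interactions outside a set of small measure, we prove in every dimension that the ground state is unique and has stretched-exponentially decaying correlations. In two dimensions the Hall conductance equals the non-interacting Chern number throughout the interval, while the density varies. No many-body gap, mobility gap or level-spacing estimate is assumed.

## 1. Introduction and results

A Hall plateau is a range of electron *densities* on which the Hall conductance is constant. In a spectral gap the density does not depend on the chemical potential, so a plateau requires gapless localized states. The known results fall into three groups.

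* **Disorder without interaction.** Quantization and plateaux were proved by Bellissard, van Elst and Schulz-Baldes [BES] and by Aizenman and Graf [AG]. See also [EGS].
* **Interaction with a spectral gap.** Quantization was proved by Hastings and Michalakis [HM]. See also [BBDF], and [KS, BST] for states assumed to be invertible. The gap and the integer persist under weak interactions [GMP, DS, H2], for arbitrary magnetic flux [MMMTW].
* **Disorder and interaction.** Hastings [H1] derived quantization from three hypotheses on the interacting system: a many-body mobility gap, a lower bound on the first excitation energy, and a propagation bound. Localization has been proved for the ground state of a quasi-periodic chain [M], in Hartree–Fock theory [D], and in fixed energy intervals of the random XXZ chain [EK].

To my knowledge, neither a Hall plateau nor the persistence of ground-state localization has been proved for gapless, weakly interacting fermions at positive density in a random potential. We prove both, for most weak interactions.

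### The model

Each site of $\mathbb Z^d$ carries $\nu$ fermionic modes. We use the sup-distance, with balls $B(x,r)$ and $r$-neighbourhoods $X^{+r}$. The algebra generated by the modes in $X$ is $\mathcal A_X$, and $\tau_u$ denotes translation. An operator is *neutral* if it commutes with the particle number.

Let $h=h_0+v$, where $h_0$ is self-adjoint, translation invariant and of finite range. This includes the Haldane model and the Hofstadter model at rational flux. The potential is $v=\sum_{x,j}v_{x,j}\Pi_{x,j}$, where the coordinate projections $\Pi_{x,j}$ partition the modes of each site in a fixed way. The $v_{x,j}$ are i.i.d., with a compactly supported density $\rho$ of bounded variation.

Put $G(z)=(h-z)^{-1}$ and $p=1(h<\mu)$, and let $\mathcal N(\mu)$ be the integrated density of states. We make two one-particle assumptions on a compact interval $I$.

**(L)** For some $s\in(0,1)$, we have $\mathbb E|G(\mu+iy)(m,m')|^s\le Ce^{-c|m-m'|}$ for all modes $m,m'$, all $\mu\in I$ and all $y\ne0$.

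**(N)** For each $\mu\in I$, with positive probability $p$ has a nonzero matrix element between two different sites.

Condition (L) is the usual fractional-moment condition [AWa]. In $d=2$ it implies [BES, AG, EGS] that
$$\mathrm{Ch}=-2\pi i\operatorname{tr}p\,[[p,\Lambda_1],[p,\Lambda_2]],\qquad \Lambda_j=1(x_j\ge0),$$
is almost surely a fixed integer, independent of $\mu\in I$. Condition (N) excludes only atomic insulators, including the empty and full states. It is automatic if $\mathrm{Ch}\neq0$.

Fix $a\in(0,1)$. Let $V=\sum_XV_X$ be any translation-invariant interaction with neutral self-adjoint terms and $\sum_{X\ni0}e^{(\operatorname{diam}X)^a}\|V_X\|<\infty$.

To say what "most interactions" means, we parametrize a cube of interactions. Let $e_{\alpha\beta}$ be the matrix units of $\mathcal A_X$ in the occupation basis. Let $\mathcal B_X$ consist of the operators $e_{\alpha\alpha}$, $e_{\alpha\beta}+e_{\beta\alpha}$ and $i(e_{\alpha\beta}-e_{\beta\alpha})$, where $\alpha<\beta$ have equal particle number. Every neutral self-adjoint contraction in $\mathcal A_X$ is a combination of these with coefficients in $[-1,1]$. Set
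$$\Phi_\xi=\sum_X\sum_{O\in\mathcal B_X}\xi_{X,O}\,e^{-(\operatorname{diam}X)^a-|X|^2}\,O .$$
There is one parameter $\xi_{X,O}\in[-1,1]$ for each translation class of pairs $(X,O)$, so $\Phi_\xi$ is translation invariant. The parameters carry the uniform product probability measure. The Hamiltonian is
$$H=d\Gamma(h-\mu)+\lambda V+\lambda^N\Phi_\xi .$$

For a cube $B$, let $H_B$ be the sum of the terms supported in $B$. On the torus $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, let $H_{\mathbb T}$ contain the terms of diameter at most $L/10$.

In $d=2$ we insert fluxes $\theta\in\mathbb R^2$ as follows. Let $O$ be neutral and supported in a set $X\subset\mathbb T$ of diameter at most $L/10$. Lift $X$ to $\mathbb Z^2$ and put
$$O(\theta)=e^{i\theta\cdot Q}Oe^{-i\theta\cdot Q},\qquad Q_j=\sum_{x\in X}\lfloor x_j/L\rfloor\hat N_x ,$$
where $\hat N_x$ counts the particles at $x$. This does not depend on the lift. Twisting each term defines $H_{\mathbb T}(\theta)$, with ground energy $E(\theta)$ and ground projection $P(\theta)$. As in [H1, HM], the Hall conductance in units of $e^2/h$ is given by the Kubo formula at zero flux:
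$$\sigma_L=2\pi i\operatorname{Tr}P[\partial_1P,\partial_2P]\big|_{\theta=0}.$$

### Results

**Theorem 1.** *There is $a_0=a_0(d)>0$ with the following property. Assume* (L) *and* (N), *and fix $a\in(0,a_0]$, $V$ and $N\ge1$. There are $\lambda_0,b,C>0$ such that, for each $\lambda\in(0,\lambda_0]$, there is a set $\Xi_\lambda$ of parameters of measure at least $1-\lambda^N$ for which the following statements hold. They hold for every $\xi\in\Xi_\lambda$, every $\mu\in I$ and all $L,r\ge C$. Probabilities refer to the potential alone.*

**(a) Localization.** *Almost surely $H$ has exactly one ground state $\omega$ on $\mathbb Z^d$. With probability at least $1-e^{-r^b}$,*
$$|\omega(AA')-\omega(A)\omega(A')|\le e^{-r^b}\|A\|\|A'\|$$
*for all $A,A'\in\mathcal A_{B(0,r^2)}$ whose supports are more than $2r$ apart.*

**(b) Structure.** *Let $(\log L)^C\le r\le\sqrt L$. With probability at least $1-e^{-r^b}$, the ground state of $H_{\mathbb T}$ is simple with gap at least $e^{-r^a}$. On the same event, its product with the ground state of the free system $-d\Gamma(h_{\mathbb T}-\mu)$ is within $e^{-r^b}$ of a number-conserving circuit of range $r$ applied to an occupation basis vector.*

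**(c) Quantization.** *Let $d=2$. With probability at least $1-e^{-L^b}$, the ground state of $H_{\mathbb T}(\theta)$ is simple for all $\theta$, and*
$$|\sigma_L-\mathrm{Ch}|\le e^{-L^b},\qquad \sup_\theta|E(\theta)-E(0)|\le e^{-L^b}.$$

**(d) Density.** *The mean ground-state density on $\mathbb T$ differs from $\mathcal N(\mu)$ by at most $C\sqrt\lambda+o(1)$ as $L\to\infty$.*

If $\mathcal N$ is not constant on $I$, then (c) and (d) give a Hall plateau whose width in density stays bounded below as $\lambda\to0$.

The exceptional set disappears if the couplings themselves carry a little disorder.

**Theorem 2.** *Assume* (L), *and let the $\xi_{X,O}$ instead be independent and uniform for all pairs $(X,O)$. Then* (a)–(d) *hold for all small $\lambda>0$ and all $\mu\in I$, with probabilities taken over $(v,\xi)$.*

**Scope.** As in KAM theory, Theorem 1 covers most interactions within $O(\lambda^N)$ of any given $\lambda V$. It does not cover a prescribed one, such as the pure Hubbard interaction. We take the Kubo formula as the definition of the conductance. We do not prove dynamical localization of excited states.

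**An example.** Let $I$ lie in a gap of a Chern insulator $h_0$. Give each mode an independent potential, uniform on $[-\epsilon,\epsilon]$ with probability $1-\epsilon$ and uniform on $[-A,A]$ otherwise. For large $A$ the spectrum covers $I$, so $\mathcal N$ is strictly increasing there.

As a function of $v_m$, the entry $G(m,m')$ has the form $\alpha/(v_m-\beta)$. Hence
$$\mathbb E|v_mG(m,m')|^s\le(\epsilon^s+C_A\epsilon)\,\mathbb E|G(m,m')|^s .$$
Iterating $G=G_0-G_0vG$ gives (L) uniformly for small $\epsilon$, as in [A]. By dominated convergence and integrality, $\mathrm{Ch}$ is the Chern number of $h_0$ for small $\epsilon$.

### Method

After conjugation by a circuit, we certify by a local operator inequality that all low-energy states have prescribed occupations near a given site. A Newton step improves the accuracy of these certificates. An isolated defect can be repaired if its local gap is not too small. These two operations drive a multiscale analysis in the sense of [FS]. Iterated local rotations appear in [BHM, I].

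The main difficulty is to bound the gap of a defect from below. Concavity of the ground energy shows that, for most interactions, translation-invariant sums of few-body operators cannot distinguish low-energy states. This idea comes from the isolation lemma [MVV] and from [AWe]. We then show that a defect with a tiny gap would produce such a distinguishing sum. Its support is small because defects have sparse cores. Only one translate contributes, because the random density profile marks the position of the defect.

We use the Wegner and Combes–Thomas estimates [AWa] and the following inequality of Janson [J]. If $n$ variables in $[-1,1]$ have a dependency graph with degrees less than $\Delta$, then their average deviates from its mean by at least $\gamma$ with probability at most
$$2e^{-\gamma^2n/(2\Delta)}.\tag{1}$$

## 2. Deterministic lemmas

In this section we work on $\mathbb T$ with $2\nu$ modes per site.

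A Hamiltonian is *$R$-local* if $K=\sum_xk_x$, with $k_x\in\mathcal A_{B(x,R)}$ neutral, self-adjoint and of norm at most a fixed $J$. A *circuit* is a product of layers. Each layer is a product of neutral unitaries (gates) with disjoint supports. The *range* is the sum over layers of the largest gate diameter, counted as at least 1. Conjugation by a circuit enlarges supports by at most its range.

For an integer $r\le L$, we can partition $\mathbb T$ into boxes with sides in $[r,2r]$, and colour them with $3^d$ colours so that boxes of equal colour are more than $r$ apart. We call this an *$r$-partition*.

Fix an occupation basis vector $\Omega$. Let $P_X\in\mathcal A_X$ project onto its occupation pattern in $X$, and put $q_X=1-P_X\le\sum_{x\in X}q_x$.

Restriction identifies $\mathcal A_X$ with all operators on $F_X=\mathcal A_X\Omega=\operatorname{Ran}P_{X^c}$. In particular, vectors $\varphi,\varphi'\in F_X$ define $|\varphi\rangle\langle\varphi'|_X\in\mathcal A_X$. For neutral $A$, let $E_X(A)\in\mathcal A_X$ be the neutral operator corresponding to the compression of $A$ to $F_X$.

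For self-adjoint $A\in\mathcal A_X$ we have $\|AP_X\|=\|A\Omega\|$, and so
$$\|A-q_XAq_X\|\le2\|A\Omega\|.\tag{2}$$
For neutral $A\in\mathcal A_Y$ we have $E_X(A)\in\mathcal A_{X\cap Y}$ and $P_{Y\setminus X}AP_{Y\setminus X}=E_X(A)P_{Y\setminus X}$. Hence every state $\omega$ satisfies
$$|\omega(A)-\omega(E_X(A))|\le3\|A\|\,\omega(q_{Y\setminus X})^{1/2}.\tag{3}$$

For a family $T=(T_\alpha)$ of operators, define
$$\mathcal D_T(K)=\sum_\alpha\operatorname{Re}T_\alpha^*[T_\alpha,K]=\sum_\alpha\Big(\tfrac12\{T_\alpha^*T_\alpha,K\}-T_\alpha^*KT_\alpha\Big).$$
Integrals are allowed in place of sums. The *weight* of $T$ is $\|\sum T_\alpha^*T_\alpha\|$.

If the weight is at most $w$, then $\|\mathcal D_T(A)\|\le2w\|A\|$. The map $\mathcal D_T$ vanishes on neutral operators supported away from $T$. Nonnegative combinations of such maps are again of this form. In a ground state of $K$, the expectation of $\mathcal D_T(K)$ is nonpositive.

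**Definition.** A site $x$ is *$(R,\delta,w)$-regular* for $(K,\Omega)$ if:

* **(R1)** $\|q_xK\Omega\|\le\delta$;
* **(R2)** there is a family $T$ in $\mathcal A_{B(x,R)}$ of weight at most $w$, with every $T_\alpha\Omega=0$, such that $q_x\le\mathcal D_T(K)+\delta$.

We call (R2) the *certificate* at $x$, and write $\mathcal D_x$ for its map. Suppose neutral terms are added to $K$, and those meeting $B(x,R)$ have total norm $\gamma$. For $w\ge1$, regularity persists with
$$\delta\ \text{ replaced by }\ \delta+2w\gamma.\tag{4}$$

**Conventions for this section.** The Hamiltonian $K$ is $R$-local and $e_0=\langle\Omega,K\Omega\rangle$. "Regular" means $(R,\delta,w)$-regular. We assume that $1\le R\le\min(w,L/100)$, that $w$ is large in terms of $d,\nu,J$, and that $\delta\le w^{-1/\kappa}$.

The symbol $O(\gamma)$ denotes a quantity of norm at most $w^{C}\gamma$, with $C=C(d)$. We choose $\kappa=\kappa(d)\le1/100$ so small that each of the finitely many factors $w^C$ below is at most $\delta^{-1/100}$.

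To *reset* $\Lambda$ to a unit vector $\varphi\in F_\Lambda$ means to apply the channel with Kraus operators $T_\alpha=|\varphi\rangle\langle\alpha|_\Lambda$, where $\alpha$ runs over the occupation basis of $F_\Lambda$.

**Lemma 1 (resetting).** *Let $Z\in\mathcal A_\Lambda$ be neutral and self-adjoint with $\|Z\|\le1$. Let $\psi$ be a ground state of $K+Z$, and let $X\subset\Lambda$. Put*
$$e(S)=\min\operatorname{spec}E_S(K+Z),\qquad Y=\Lambda^{+2R}\setminus X,\qquad\beta=6(1+J|\Lambda^{+R}|)\|q_Y\psi\|.$$
*Resetting $\Lambda$ to $\varphi$ raises the energy of $\psi$ by at most $\langle\varphi,(K+Z)\varphi\rangle-e(X)+\beta$. In particular, $e(X)\le e(\Lambda)+\beta$.*

*Proof.* Let $K'$ be $Z$ plus the terms of $K$ that meet $\Lambda$. The energy change is $\langle\psi,A\psi\rangle$, where $A=\sum T_\alpha^*K'T_\alpha-K'$. We have
$$P_YAP_Y=\big(\langle\varphi,K'\varphi\rangle-E_X(K')\big)P_Y\le\Delta P_Y,\qquad\Delta=\langle\varphi,(K+Z)\varphi\rangle-e(X),$$
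because the other terms of $K$ cancel in $\Delta$. Both $\|A\|$ and $|\Delta|$ are at most $2\|K'\|$. Therefore $\langle\psi,A\psi\rangle\le\Delta+6\|K'\|\|q_Y\psi\|$. The energy change is nonnegative, so minimizing over $\varphi$ gives the last claim. ∎

**Lemma 2 (local gap).** *Suppose all sites of $Y=\Lambda^{+2R}$ are regular and $|Y|\le w^{d+1}$. Put $g=1/(8w|Y|)$. Then $\langle\varphi,K\varphi\rangle\ge e_0+g$ for every unit vector $\varphi\in F_\Lambda$ orthogonal to $\Omega$.*

*Proof.* Let $\psi$ be a ground state of $K-2gq_\Lambda$, and let $x\in Y$. The operator $\mathcal D_x(q_\Lambda)$ lies in $\mathcal A_Y$ and annihilates $\Omega$. By (2) it is at most $2wq_Y$. The certificate at $x$ then gives
$$\langle q_x\rangle_\psi\le\delta+4gw\langle q_Y\rangle_\psi .$$
Summing over $x$ yields $\langle q_Y\rangle_\psi\le2|Y|\delta$. Lemma 1 with $X=\emptyset$ now gives $\langle\varphi,K\varphi\rangle-2g\ge e_0-O(\delta^{1/2})$. ∎

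**Lemma 3 (local inverse).** *Suppose all sites of $B(x,7R)$ are regular. Let $f\in F_{B(x,2R)}$ be orthogonal to $\Omega$ and have the same particle number. There is a neutral anti-self-adjoint $A\in\mathcal A_{B(x,3R)}$ with*
$$A=O(\|f\|),\qquad[K,A]\Omega=f+O(\delta^{1/8}\|f\|).$$

*Proof.* Assume $\|f\|=1$. Let $X=B(x,3R)$, $\Lambda=B(x,5R)$ and $K_\Lambda=E_\Lambda(K)-e_0$. By (R1), (2) and Lemma 2,
$$K_\Lambda=K^\perp+O(\delta),\qquad K^\perp=q_\Lambda K_\Lambda q_\Lambda\ge gq_\Lambda .$$
Let $u_0\in F_\Lambda\ominus\Omega$ solve $K^\perp u_0=f$.

Put $s=\delta^{1/8}$ and $Z=-s(|f\rangle\langle\Omega|+|\Omega\rangle\langle f|)_{B(x,2R)}$. By ordinary perturbation theory, $K_\Lambda+Z$ has gap at least $g/2$ on $F_\Lambda$, and its ground vector is $\Omega+su_0+O(s^2)$.

The certificates at the sites of $\Lambda^{+2R}\setminus X$ are unaffected by $Z$. By Lemma 1, some unit vector of $F_X$ has energy within $O(\delta^{1/2})$ of the minimum of $K_\Lambda+Z$. The ground vector is therefore within $O(\delta^{1/4})$ of $F_X$. It follows that $u=P_{X^c}u_0$ satisfies
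$$u-u_0=O(s+\delta^{1/4}/s)=O(\delta^{1/8}).$$

Take $A=(|u\rangle\langle\Omega|-|\Omega\rangle\langle u|)_X$. Since $[K,A]\in\mathcal A_\Lambda$, we get
$$[K,A]\Omega=K_\Lambda u-AK_\Lambda\Omega=f+O(\delta^{1/8}).\qquad∎$$

**Lemma 4 (Newton step).** *Suppose all sites outside $D$ are regular. There is a circuit $W$ of range at most $CR$, with $C=C(d)$, such that all sites outside $D^{+CR}$ are $(CR,\delta^{11/10},2w)$-regular for $(W^*KW,\Omega)$.*

*Proof.* Order the sites and write
$$K\Omega=e_0\Omega+\sum_xf_x,\qquad f_x=q_x\prod_{y<x}P_y\,K\Omega\in F_{B(x,2R)}.$$
For $x\notin D^{+7R}$ we have $\|f_x\|\le\delta$. Lemma 3 gives $A_x=O(\delta)$ with $f_x+[K,A_x]\Omega=O(\delta^{9/8})$. Put $A_x=0$ for all other $x$.

For each box of a $\lceil7R\rceil$-partition, form the gate $\exp\sum_{x\in\text{box}}A_x$. Let $W$ be the product of these gates, with one layer per colour, and put $K'=W^*KW$. Only $O(1)$ gates act on a given $k_y$, so
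$$W^*k_yW=k_y+\sum_x[k_y,A_x]+O(\delta^2).$$
A term supported away from $z$ contributes nothing to $q_zK'\Omega$. Thus, for $z\notin D^{+12R}$,
$$q_zK'\Omega=\sum_{x\in B(z,5R)}q_z\big(f_x+[K,A_x]\Omega\big)+O(\delta^2)=O(\delta^{9/8}).\tag{5}$$
This proves (R1).

By (4), the old certificates give $Y_y:=\mathcal D_y(K')-q_y\ge-\delta'$ for $y\notin D$, with $\delta'=O(\delta)$. Let $x$ be farther than a large multiple of $R$ from $D$. Then $Y_x$ is supported in a ball $B$ of radius $C'R$ disjoint from $D$.

The family $T$ at $x$ satisfies $T_\alpha=T_\alpha q_{B(x,R)}$. Hence (5) gives
$$Y_x\Omega=\tfrac12\sum_\alpha T_\alpha^*T_\alpha\,q_{B(x,R)}K'\Omega=O(\delta^{9/8}).$$
By (2), $Y_x\ge-\delta'q_B-O(\delta^{9/8})$. Bounding $q_B$ by the certificates at the sites of $B$, we obtain
$$q_x\le\mathcal D_x(K')+\delta'\sum_{y\in B}\mathcal D_y(K')+O(\delta^{9/8}).$$
This certificate has weight at most $w(1+\delta'|B|)\le2w$. ∎

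**Lemma 5 (repair).** *Put $X=B(z,R)$ and $\Lambda=B(z,8R)$. Suppose all sites of $B(z,10R)\setminus X$ are regular. Suppose also that $E_\Lambda(K)$ has a simple lowest eigenvalue on $F_\Lambda$, with gap at least $\varepsilon=1/w$.*

*Then there are a gate $W\in\mathcal A_X$ and an occupation vector $\Omega'\in F_X$ such that all sites of $B(z,4R)$ are $(15R,\delta^{1/5},w^{C_1})$-regular for $(W^*KW,\Omega')$. Here $C_1=C_1(d)\ge1$. Regularity at other sites is unchanged.*

*Proof.* Let $K_\Lambda\ge0$ be $E_\Lambda(K)$ minus its minimum. Let $\varphi\in F_X$ be a ground vector of $E_X(K)$ with definite particle number. Lemma 1 gives $\langle\varphi,K_\Lambda\varphi\rangle=O(\delta^{1/2})$. Hence
$$K_\Lambda\varphi=O(\delta^{1/4}),\qquad K_\Lambda\ge\varepsilon(1-|\varphi\rangle\langle\varphi|_\Lambda)-O(\delta^{1/4}).\tag{6}$$
Choose an occupation vector $\Omega'\in F_X$ with the particle number of $\varphi$, and a neutral unitary $W\in\mathcal A_X$ with $W\Omega'=\varphi$. Put $K'=W^*KW$. From now on $P$ and $q$ refer to $\Omega'$.

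The terms meeting $X$ stay inside $B(z,3R)$, so nothing changes at sites outside $B(z,4R)$. For $x\in B(z,4R)$, the vector $q_xK'\Omega'$ lies in $F_\Lambda$, and it is $O(\delta^{1/4})$ by (6). This proves (R1).

Take $T_\alpha=|\Omega'\rangle\langle\alpha|_\Lambda$ for the occupation vectors $\alpha\ne\Omega'$ of $F_\Lambda$. Put $A=\mathcal D_T(K')$ and $Y=\Lambda^{+2R}\setminus\Lambda$. Then $A\in\mathcal A_{\Lambda\cup Y}$, $A=O(1)$, and $A\Omega'=\frac12q_\Lambda K'\Omega'=O(\delta^{1/4})$. By (6),
$$P_YAP_Y=\mathcal D_T(W^*K_\Lambda W)P_Y=W^*K_\Lambda W\,P_Y+O(\delta^{1/4})\ge\varepsilon q_\Lambda P_Y-O(\delta^{1/4}).$$
Apply (2) with $q_{\Lambda\cup Y}=q_\Lambda P_Y+q_Y$, and bound the cross terms by Cauchy–Schwarz. This gives
$$A\ge\tfrac\varepsilon2q_\Lambda P_Y-\big(\|A\|+2\|A\|^2/\varepsilon\big)q_Y-O(\delta^{1/4}).$$
Thus $q_\Lambda\le(2/\varepsilon)A+w^Cq_Y+O(\delta^{1/4})$. Bounding $q_Y$ by the certificates at the sites of $Y$ proves (R2). ∎

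The proof involves only terms supported in $B(z,13R)$. Repairs whose centres are at least $30R$ apart can therefore be made simultaneously.

## 3. Scales and initial frames

Following the doubling idea used in [H2], add an uncoupled free copy of the fermions:
$$\widehat H=H-d\Gamma_{\rm aux}(h-\mu).$$
We call the original modes *physical*. Let $\widehat H^{[r]}$ contain the terms of diameter at most $r$. It is $r$-local, with $J$ uniform in $\lambda\le1$, $\xi$ and $\mu$. Since $\sum_n(4^\nu(2r+1)^d)^ne^{-n^2}\le e^{C\log^2r}$, we have for large $r$:
$$\text{the terms of diameter}>r\text{ containing a given site have total norm}\le e^{-r^a/2}.\tag{7}$$

We now choose constants depending only on $d$, in this order.

1. Let $\Theta=160C_1/\kappa$, and choose $n_0$ with $(11/10)^{n_0}\ge9\Theta$.
2. Choose $C_2\ge60$ as follows. Starting from radius $2r$, a sequence of $n_0$ Newton steps has total range at most $C_2r/2$, enlarges $D$ by at most $C_2r/2$, and ends with locality and regularity radii at most $C_2r$.
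3. Let $M_0=100C_2$, and choose $a_0\le1/(d+5)$ with $M_0^{a_0}\le2$.

For $a\le a_0$, put $M=\Theta^{1/a}\ge M_0$ and
$$L_k=M^k,\qquad t_k=L_k^a=\Theta^k,\qquad\delta_k=e^{-t_k/8},\qquad w_k=\delta_k^{-\kappa/2}.$$
We consider only levels $k$ above a large constant, which is independent of $\lambda,\xi,\mu$. On $\mathbb T$ we also require $100L_k\le L$.

We shall define random sets $D_k$ by translation-covariant rules such that
$$\text{the event }x\in D_k\text{ depends only on the Hamiltonian in }B(x,10L_k).\tag{8}$$
Put $\pi_k=\mathbb P(x\in D_k)$. A *level-$k$ frame* consists of a circuit $U_k$ of range at most $L_k$ and an occupation vector $\Omega_k$, such that every site outside $D_k$ is $(L_k,\delta_k,w_k)$-regular for $(U_k^*\widehat H_{\mathbb T}U_k,\Omega_k)$. Frames may depend on the potential in any way. Only the sets $D_k$ need to be local.

Let $\mathcal C$ be the union of the boundaries of two rectangles, symmetric about the real axis, with a common side on $\operatorname{Re}z=\mu$. Choose them to cover all one-particle spectra, with their other sides at distance at least 1 from these spectra.

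**Lemma 6.** *Let $h'$ be the one-particle operator on a finite cube or torus $\Lambda'$, with the same potential as $h$ on $B(m,\ell)\subset\Lambda'$. Let $G'$ be its resolvent, $\chi=1_{B(m,\ell/2)}$, and $\mathbf e_m$ the basis vector of the mode $m$. Then*
$$\mathbb E\int_{\mathcal C}\|G'(z)\mathbf e_m-\chi G(z)\mathbf e_m\|\,|dz|\le C|\Lambda'|e^{-c\ell}.$$
*The same bound holds for $\mathbb E\sup_f\|f(h')\mathbf e_m-\chi f(h)\mathbf e_m\|$, where $f(E)=1(\pm(E-\mu)>0)\,e^{-t|E-\mu|}$ and $t\ge0$.*

*Proof.* For large $\ell$ the difference equals $-G'[h,\chi]G\mathbf e_m$. On the common side, Wegner's estimate gives $\mathbb E\|G'\|^s\le C|\Lambda'|$. By (L) and Cauchy–Schwarz, the moment of order $s/2$ of the difference is at most $C|\Lambda'|e^{-c\ell}$. Its norm is also at most $2/|y|$, and $|y|^{s/2-1}$ is locally integrable. On the other sides use Combes–Thomas. The last claim follows from Cauchy's formula, since $\mu$ is almost surely not an eigenvalue. ∎

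**Lemma 7.** *If $0\le\lambda\le\delta_k^2$, there is a level-$k$ frame, with a set $D_k$ satisfying* (8) *and $\pi_k\le e^{-\kappa t_k/100}$. Neither the frame nor $D_k$ depends on the interaction.*

*Proof.* Write $R=L_k$, $\delta=\delta_k$, $\ell=\lfloor R^{1/(d+4)}\rfloor$ and $\varepsilon_0=\delta^{\kappa/8}$. Here *negligible* means at most $e^{-c\ell}$ for some fixed $c>0$.

*The bad set.* Put $s_m=1(h_{B(m,\ell)}<\mu)\mathbf e_m$. Let $h_x=h_{B(x,10R)}$, let $p_x$ be its Fermi projection, and let $\hat h=|h_x-\mu|$. Declare $x\notin D_k$ if $\hat h\ge\varepsilon_0$ and, for all modes $m$ in $B(x,9R)$,
$$\|p_x\mathbf e_m-s_m\|+\sup_{t\ge0}\|1_{B(m,\ell)^c}\,e^{-t\hat h}\mathbf e_m\|\le e^{-c\ell}.$$
For small $c$, Lemma 6 and Wegner's estimate give the bound on $\pi_k$.

*The circuit.* Let $S$ be the self-adjoint part of the matrix with columns $s_m$. On the doubled one-particle space put $A=\frac\pi2S\otimes\sigma^1$, where $\sigma^j$ are the Pauli matrices. This operator has range $\ell$ and norm at most $C\ell^d$. We approximate $e^{iA}$ by a circuit, in the spirit of [HHKL].

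Take an $\ell^{d+3}$-partition. Let $A_j$ be the compression of $A$ to the boxes of colours at most $j$, with $A_0=0$. Then $e^{iA}$ is the ordered product of the factors
$$e^{iA_j}e^{-iA_{j-1}}=1+i\int_0^1e^{itA_j}(A_j-A_{j-1})e^{-itA_{j-1}}\,dt .$$
In the $j$th factor, compress both $A_j$ and $A_{j-1}$ to the $\ell^{d+3}/3$-neighbourhoods of the boxes of colour $j$. The difference $A_j-A_{j-1}$ is supported within $\ell$ of those boxes. Terms of order at most $\ell^{d+1}$ in the Taylor series of the integrand are therefore unchanged, and the error is negligible. The modified factors are block-diagonal unitaries. Their product $u$ has range at most $R$, and its second quantization is our circuit $U_k$.

Let $x\notin D_k$ and $u_x=\exp(\frac{i\pi}2p_x\otimes\sigma^1)$. The columns of $S-p_x$ in $B(x,8R)$ are negligible. By Duhamel's formula, so are the columns of $u-u_x$ and $u^*-u_x^*$ in $B(x,7R)$. Also
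$$u_x^*\big((h_x-\mu)\otimes\sigma^3\big)u_x=\hat h\otimes\sigma^3 .$$
Hence the columns of $u^*((h_{\mathbb T}-\mu)\otimes\sigma^3)u-\hat h\otimes\sigma^3$ in $B(x,R)$ are negligible.

*The certificates.* Let $\Omega_k$ have all physical modes empty and all auxiliary modes full. Let $c(f)$ denote either a physical annihilation operator or an auxiliary creation operator, so that $c(f)\Omega_k=0$. Put $K=U_k^*\widehat H_{\mathbb T}U_k$. For $f$ supported in $B(x,R)$, we have shown that
$$\|[c(f),K]-c(\hat hf)\|\le(e^{-c\ell}+C\lambda R^d)\|f\|\le CR^d\delta^2\|f\|.$$
Moreover $q_x\le\sum c(\mathbf e_m)^*c(\mathbf e_m)$, where the sum runs over the $2\nu$ modes at $x$. These two facts give (R1).

For $f_t=e^{-t\hat h}\mathbf e_m$ we have the identity
$$2\operatorname{Re}\int_0^{\varepsilon_0^{-2}}c(f_t)^*c(\hat hf_t)\,dt=c(\mathbf e_m)^*c(\mathbf e_m)-c(f_{\varepsilon_0^{-2}})^*c(f_{\varepsilon_0^{-2}}).$$
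The last term has norm at most $e^{-2/\varepsilon_0}$. Take the family $\sqrt2\,c(1_{B(x,R)}f_t)$, for $0\le t\le\varepsilon_0^{-2}$ and all $2\nu$ modes at $x$. It satisfies (R2), with error at most $CR^d\delta^2\varepsilon_0^{-2}\le\delta$ and weight at most $4\nu\varepsilon_0^{-2}\le w_k$. ∎

Let $k_0$ be the largest $k$ with $\lambda\le\delta_k^2$. We use Lemma 7 for all $k\le k_0$. Note that $k_0\to\infty$ as $\lambda\to0$.

**Lemma 8.** *Given a level-$j$ frame, let $B$ be a cube, and suppose $Y\cap D_j=\emptyset$ and $Y^{+4L_j}\subset B$. If the $\widehat H_B$-energy of a state $\omega$ is within $\varepsilon'$ of the minimum, then*
$$\omega(U_jq_YU_j^*)\le|Y|\Big(2\delta_j+w_j\big(2\varepsilon'\|\widehat H_B\|\big)^{1/2}\Big).$$

*Proof.* By (4) and (7), the certificates in $Y$ hold for $\widehat H_B$ with error $2\delta_j$. Conjugate them by $U_j$. For $H'=\widehat H_B-\min\operatorname{spec}\widehat H_B\ge0$ and any $T$ of weight at most $w_j$,
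$$\omega(\mathcal D_T(H'))\le\operatorname{Re}\omega\Big(\sum T_\alpha^*T_\alpha H'\Big)\le w_j\,\omega(H'^2)^{1/2}\le w_j(\varepsilon'\|H'\|)^{1/2}.\qquad∎$$

Choose the physical orbital that maximizes $\operatorname{Var}p(m,m)$, and let $n_y$ be its occupation at the site $y$. Suppose $y\notin D_j^{+L_j}$ and $B\supset B(y,5L_j)$. By Lemma 8 and (3), every ground state $\omega$ of $\widehat H_B$ satisfies
$$|\omega(n_y)-\langle U_j\Omega_j,n_yU_j\Omega_j\rangle|\le\delta_j^{1/3}.\tag{9}$$

## 4. The induction

Let $k\ge k_0$, and suppose frames exist up to level $k$. We use both level $k$ and a much lower level $i$. Set
$$t=t_k,\qquad\varepsilon=e^{-10t},\qquad i=\Big\lfloor\frac{ak}{100(d+6)}\Big\rfloor,\qquad\gamma=L_i^{-3}.$$
Then $L_i^{d+6}\le t^{1/100}$, while $\delta_i$ decays faster than every power of $L_k$. Let $Y_0$ be a cube centred at 0 with $t^{1/3}\le|Y_0|\le2t^{1/3}$.

### 4.1 The density profile

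Let $\eta_y$ be the expectation of $n_y$ in the normalized ground projection of $H_{B(y,5L_i)}$. For fixed $\xi$, this is a stationary random field with range of dependence $10L_i$. Let $\bar\eta$ be its mean, and let $c(u)=\operatorname{Cov}(\eta_0,\eta_u)$.

**Lemma 9.** *For small $\lambda$, we have $c(u)\le c(0)-20\gamma$ for all $u\ne0$.*

*Proof.* We first show that some $p(m,m)$ has positive variance. Resample one variable $v_{x,j}$, and mark the resulting objects by primes. In finite volume,
$$\operatorname{tr}(h-\mu)(p'-p)=\operatorname{tr}|h-\mu|(p-p')^2 .$$
Add the same identity with primed and unprimed objects exchanged, and take strong limits. This gives
$$(v'_{x,j}-v_{x,j})\operatorname{tr}\Pi_{x,j}(p-p')\ge\big\||h-\mu|^{1/2}(p-p')\big\|^2 .$$
If all diagonal entries of $p$ were almost surely constant, we would get $p=p'$. Then $p$ would commute with every $\Pi_{x,j}$, contradicting (N). The variances are continuous in $\mu$ by Wegner's estimate, so their maximum is bounded below on $I$.

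Apply (9) with $j=\min(i,k_0)$, once with the interaction and once without it. The frame is the same in both cases. Together with Lemma 6, this shows that $\eta_0-p(m,m)\to0$ in probability as $\lambda\to0$, uniformly in $k,\xi,\mu$. Thus $c(0)$ is bounded below by a positive constant.

Let $n=\lceil11L_i\rceil$. By independence and stationarity,
$$2c(0)=\|\eta_0-\eta_{nu}\|_2^2\le n^2\|\eta_0-\eta_u\|_2^2=2n^2(c(0)-c(u)).$$
Finally $c(0)/n^2\ge20\gamma$, since $L_i$ is large. ∎

### 4.2 The next bad set

For a site $x$, put $\mathfrak B=B(x,3L_{k+1})$. We declare $x\notin D_{k+1}$ if either $D_k\cap B(x,L_{k+1})=\emptyset$ or all five conditions below hold.

* **(G1)** The set $D_k\cap B(x,L_{k+1})$ has diameter at most $30L_k$.
* **(G2)** $|D_i\cap\mathfrak B|\le t^{1/4}$.
* **(G3)** $\operatorname{dist}(\mu,\operatorname{spec}h_{\mathfrak B})\ge e^{-t}$.
* **(G4)** Whenever $Y$ and $Y+u$ are translates of $Y_0$ inside $\mathfrak B$,
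$$\Big||Y|^{-1}\sum_{y\in Y}(\eta_y-\bar\eta)(\eta_{y+u}-\bar\eta)-c(u)\Big|\le\gamma .$$
* **(G5)** For every $X\subset\mathfrak B$ with $\operatorname{diam}X\le40L_k$ and $|X|\le\sqrt t$, and every neutral physical $O\in\mathcal A_X$ with $0\le O\le1$, put
$$S_O=\sum_{u:\,X+u\subset\mathfrak B}\tau_uO .$$
Any two states with $H_{\mathfrak B}$-energy within $2\varepsilon$ of the minimum give $S_O$ expectations that differ by at most $1/2$.

This definition preserves (8).

### 4.3 The next frame

Put $r=L_{k+1}/M_0$ and $R=C_2r=L_{k+1}/100$. By (7), truncation at diameter $r$ omits terms of total norm at most $e^{-\Theta t/4}$ per site. The operator $U_k^*\widehat H^{[r]}_{\mathbb T}U_k$ is $2r$-local, and by (4) all sites outside $D_k$ are $(2r,2\delta_k,w_k)$-regular for it.

Apply Lemma 4 $n_0$ times. Including $U_k$, we obtain a circuit $\widetilde U$ of range at most $R$. The Hamiltonian $K=\widetilde U^*\widehat H^{[r]}_{\mathbb T}\widetilde U$ is $R$-local, and
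$$\text{all sites outside }D_k^{+R/2}\text{ are }(R,e^{-\Theta t},1/\varepsilon)\text{-regular for }(K,\Omega_k).\tag{10}$$

A *cluster* is a set $\Gamma=D_k\cap B(x,L_{k+1})$, with $x\notin D_{k+1}$, that meets $B(x,L_{k+1}/2)$. By (G1), a cluster is at distance at least $L_{k+1}/3$ from the rest of $D_k$. Distinct clusters are therefore at least that far apart. Choose a point $z$ in each cluster. Then $\Gamma^{+R/2}\subset B(z,R)$.

**Lemma 10 (gap of a cluster).** *Let $\Lambda=B(z,8R)$. The two lowest eigenvalues of $E_\Lambda(K)$ on $F_\Lambda$, counted with multiplicity, differ by at least $\varepsilon$.*

*Proof.* Suppose not. Choose corresponding orthonormal eigenvectors $\varphi_0,\varphi_1$ with definite particle numbers. Let $\mathfrak B$ be the cube attached to a site $x$ that defines the cluster. We shall contradict (G5). Below, $o(1)$ tends to zero uniformly as $k\to\infty$.

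*Step 1: two low-energy states.* Near $z$, the operator $\widetilde U^*\widehat H^{[r]}_{\mathfrak B}\widetilde U$ has the same terms as $K$. Take one of its ground states, reset $\Lambda$ to $\varphi_0$ or to $\varphi_1$, and apply $\widetilde U$. Call the resulting states $\omega_0,\omega_1$.

By Lemma 1 with $X=\Lambda$, by (10), and by the truncation bound, both have $\widehat H_{\mathfrak B}$-energy within $2\varepsilon$ of the minimum. Since the two copies are uncoupled, the same holds for the $H_{\mathfrak B}$-energy. The two states agree on neutral operators supported outside $B(z,9R)$. The neutral projection
$$O_1=\widetilde U\,|\varphi_0\rangle\langle\varphi_0|_\Lambda\,\widetilde U^*\in\mathcal A_{B(z,9R)}$$
satisfies $\omega_0(O_1)=1$ and $\omega_1(O_1)=0$.

*Step 2: shrinking the support.* Let $j\in\{k,i\}$. Lemma 8 gives
$$\omega_\alpha\big(U_j\,q_{B(z,11R)\setminus D_j}\,U_j^*\big)\le3|\mathfrak B|\delta_j,\qquad\alpha=0,1.\tag{11}$$
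Let $0\le O\le1$ be neutral and supported in $S\subset B(z,10R)$. Replace it by $U_jE_{D_j}(U_j^*OU_j)U_j^*$, where the compression refers to $\Omega_j$. The new operator is neutral, lies between 0 and 1, and is supported in $(S^{+L_j}\cap D_j)^{+L_j}$. By (3) and (11), both expectations change by $o(1)$.

Apply this to $O_1$ with $j=k$. The support shrinks to $\Gamma^{+L_k}$. Then apply it with $j=i$. We obtain an operator $O_2$ supported in a set $X_2\subset\Gamma^{+3L_k}$. By (G2), $|X_2|\le t^{1/4}(2L_i+1)^d$.

*Step 3: removing the auxiliary fermions.* Let $P^{\rm aux}$ project onto the auxiliary ground state in $\mathfrak B$. By (G3) this state is unique, and $\omega_\alpha(1-P^{\rm aux})\le2\varepsilon e^t=o(1)$. Write $P^{\rm aux}O_2P^{\rm aux}=O_3P^{\rm aux}$. Then $O_3\in\mathcal A_{X_2}$ is physical and neutral, $0\le O_3\le1$, and
$$\omega_0(O_3)-\omega_1(O_3)=1-o(1).\tag{12}$$

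*Step 4: suppressing the translates.* Put $Y=z+Y_0$ and
$$Z_u=|Y|^{-1}\sum_{y\in Y}(\eta_y-\bar\eta)(n_{y+u}-\bar\eta).$$
The coefficients $\eta_y$ are numbers, so $Z_u=\tau_uZ_0$. We claim that, if $Y+u\subset B(z,10R)$, then
$$\omega_\alpha\big(1(|Z_u-c(u)|>5\gamma)\big)\le|\mathfrak B|^{-2}.\tag{13}$$

Form $Z_u'$ by deleting the summands with $y+u\in D_i^{+L_i}$. By (G2) they make up a fraction at most $\gamma$, so $\|Z_u-Z_u'\|\le\gamma$. By (9) and (G4), the mean of $Z_u'$ in the state $U_i\Omega_i$ is within $3\gamma$ of $c(u)$.

In that state the commuting variables $n_y$ have range of dependence $2L_i$. By (1), $Z_u'$ is within $\gamma$ of its mean, except with probability at most $e^{-t^{1/8}}$. By (3) and (11), the laws of $Z_u'$ in $U_i\Omega_i$ and in $\omega_\alpha$ differ by at most $3(3|\mathfrak B|\delta_i)^{1/2}$ on any event. This proves (13).

Let $\Pi=1(Z_0\ge c(0)-10\gamma)$. By (13) and Lemma 9,
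$$\omega_\alpha(1-\Pi)\le|\mathfrak B|^{-2},\qquad\omega_\alpha(\tau_u\Pi)\le|\mathfrak B|^{-2}\quad\text{if }u\ne0\text{ and }Y+u\subset B(z,10R).$$

Take $O=\Pi O_3\Pi$ and $X=X_2\cup Y$. Then $\operatorname{diam}X\le36L_k$ and $|X|\le\sqrt t$. There are three kinds of terms in $\omega_0(S_O)-\omega_1(S_O)$.

* The term $u=0$ contributes $1-o(1)$, by (12).
* Translates with $X+u$ disjoint from $B(z,9R)$ contribute zero.
* The remaining translates lie in $B(z,10R)$ and satisfy $0\le\tau_uO\le\tau_u\Pi$. Together they contribute $o(1)$.

The total is $1-o(1)$, contradicting (G5). ∎

We may now apply Lemma 5 to all clusters at once. A site outside $D_{k+1}$ either lies outside $D_k^{+R/2}$, or lies within $R$ of the chosen point of a cluster. All such sites are therefore $(15R,e^{-\Theta t/5},e^{10C_1t})$-regular after the repairs.

By the choice of $\Theta$, we have $e^{10C_1t}=w_{k+1}$. Restoring the truncated terms with (4) gives an error at most
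$$e^{-\Theta t/5}+2w_{k+1}(2L_{k+1}+1)^de^{-\Theta t/4}\le\delta_{k+1}.$$
The circuit has range at most $3R$. We have constructed a level-$(k+1)$ frame.

## 5. Probability estimates

**Lemma 11 (isolation).** *Suppose $\lambda^N\ge e^{-t}$. For any fixed values of $v-\mu$ in $\mathfrak B$, the set of $\xi$ for which* (G5) *fails has measure at most $e^{-t}$.*

*Proof.* Fix an admissible $X$, an operator $O\in\mathcal B_X$, and all parameters except $\xi_{X,O}$. Then $H_{\mathfrak B}=H'+sS_O$, where $s$ is uniform on $[-\sigma,\sigma]$ and
$$\sigma\ge\lambda^Ne^{-(40L_k)^a-t}\ge e^{-4t}.$$
The ground energy $f(s)$ is concave and $|\mathfrak B|$-Lipschitz.

Let $\omega$ be a state of energy at most $f(s)+2\varepsilon$. For $y>0$, the variational principle gives $f(s\pm y)\le f(s)+2\varepsilon\pm y\,\omega(S_O)$. The possible values of $\omega(S_O)$ therefore lie in an interval of length
$$\Delta_{X,O}=\frac{2f(s)-f(s+y)-f(s-y)+4\varepsilon}{y}.$$
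The function $2f(s)-f(s+y)-f(s-y)$ is nonnegative. Its integral over $\mathbb R$ is $y^2$ times the total mass of $-f''$, hence at most $2|\mathfrak B|y^2$. Taking $y=e^{-7t}$, the mean of $\Delta_{X,O}$ is at most
$$|\mathfrak B|y/\sigma+4\varepsilon/y\le(|\mathfrak B|+4)e^{-3t}.$$

There are at most $\sqrt t\,(4^\nu|\mathfrak B|)^{\sqrt t}\le e^t$ pairs $(X,O)$. By Markov's inequality, $\sum\Delta_{X,O}\le1/2$ outside a set of measure $e^{-t}$. Expanding a general $O$ in $\mathcal B_X$ then gives (G5). ∎

We next choose one set of interactions that works for every $\mu$. Let $k_1$ be the least $k\ge k_0$ with $e^{-t_k}\le\lambda^{4N}$. Since $e^{-t_{k_0+1}/4}<\lambda$, the difference $k_1-k_0$ is bounded in terms of $N$.

Fix $k\ge k_1$, and let $n$ be the number of potential variables in $\mathfrak B$. Since $\rho$ has bounded variation, the function $\rho^+(v)=\sup_{|s|\le1/n}\rho(v+s)$ has integral at most $1+C/n$. Sum the measures $\prod_j\rho^+(u_j+\mu')\,du_j$ over a $1/n$-net of points $\mu'\in I$. The resulting measure $\mathsf m_k$ has mass at most $Cn$. It dominates the law of $(v-\mu)|_{\mathfrak B}$ for every $\mu\in I$.

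By Lemma 11, Fubini's theorem and Markov's inequality,
$$\sup_{\mu\in I}\mathbb P\big(\text{(G5) fails}\big)\le\mathsf m_k\big(\text{(G5) fails}\big)\le e^{-t_k/2}\tag{14}$$
for all $\xi$ outside a set of measure $e^{-t_k/3}$. Let $\Xi_\lambda$ be the set of $\xi$ for which (14) holds at every level $k\ge k_1$. Its complement has measure at most $2\lambda^{4N/3}\le\lambda^N$.

**Proposition 12.** *Choose $0<b_0\le a/10$ with $M^{b_0}\le3/2$. For small $\lambda$, all $\xi\in\Xi_\lambda$ and all $\mu\in I$, we have $\pi_k\le\exp(-L_k^{b_0})$ at every level.*

*Proof.* For $k\le k_0$, use Lemma 7. For the boundedly many levels up to $k_1$, combine Lemma 7 with the trivial bound $\pi_{k+1}\le(2L_{k+1}+1)^d\pi_k$.

For $k\ge k_1$, argue by induction.

* By (8), condition (G1) fails with probability at most $|\mathfrak B|^2\pi_k^2$.
* If (G2) fails, then $D_i\cap\mathfrak B$ contains $\lceil t^{1/8}\rceil$ points more than $30L_i$ apart. This has probability at most $(|\mathfrak B|\pi_i)^{t^{1/8}}\le e^{-t^{1/8}}$.
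* By Wegner's estimate, (G3) fails with probability at most $C|\mathfrak B|e^{-t}$.
* The summands in (G4) have a dependency graph of degree at most $3(20L_i+1)^d$. By (1) and a union bound, (G4) fails with probability at most $e^{-t^{1/8}}$.
* Condition (G5) is controlled by (14).

Hence
$$\pi_{k+1}\le|\mathfrak B|^2\pi_k^2+3e^{-t^{1/8}}\le\exp(-L_{k+1}^{b_0}).\qquad∎$$

## 6. Proof of the theorems

We take $b$ sufficiently small and $C$ sufficiently large.

### Part (b)

Choose $k$ with $L_k\le r<L_{k+1}$. Since $r\ge(\log L)^C$, we have $|\mathbb T|\le w_k$. By Proposition 12, $D_k=\emptyset$ with probability at least $1-e^{-r^b}$. Work on this event, and write $U,\Omega,\delta,w$ for $U_k,\Omega_k,\delta_k,w_k$.

The operator $K=U^*\widehat H^{[L_k]}_{\mathbb T}U$ is $2L_k$-local, and all sites are $(2L_k,2\delta,w)$-regular for it. Lemma 2 with $\Lambda=\mathbb T$ gives $K-e_0\ge1/(8w^2)$ on $\Omega^\perp$. Condition (R1) gives $(K-e_0)\Omega=O(\delta)$. The omitted terms have total norm at most $\delta$.

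It follows that $\widehat H_{\mathbb T}$ has a simple ground state $U\Omega+O(\delta)$, with energy $e_0+O(\delta)$ and gap at least $1/(16w^2)\ge e^{-r^a}$. Since the two copies are uncoupled, this proves (b).

### Part (a)

Recall that a ground state on $\mathbb Z^d$ is a state with $\omega(A^*[H,A])\ge0$ for all local $A$. Such states exist by compactness. Given one, take its product with an even ground state of the auxiliary system. The product is a ground state of $\widehat H$.

Take a torus of side $\lceil100r^2\rceil$ whose potential agrees with the given one on $B(0,10r^2)$, and work on the event from (b). By (4) and (7), the certificates at $y\in B(0,2r^2)$ hold for the infinite system with error $3\delta$. Every ground state therefore satisfies $\omega(Uq_yU^*)\le3\delta$ at those sites.

By (3), every ground state is within $\delta^{1/3}$ of the state $U\Omega$ on $\mathcal A_{B(0,r^2)}$. The state $U\Omega$ factorizes exactly over sets more than $2r$ apart, which gives the decay of correlations. Almost surely the event occurs for arbitrarily large $r$, which gives uniqueness.

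### Part (c)

Work on the event from (b), with $r=\sqrt L$.

*Twisting the frame.* Twist each gate of $U$ to obtain $U(\theta)$. Near any site, the terms of $U(\theta)^*\widehat H^{[L_k]}_{\mathbb T}(\theta)U(\theta)$ are the terms of $K$ conjugated by a single operator $e^{i\theta\cdot Q}$. This operator commutes with every $q_y$ and multiplies $\Omega$ by a phase. Thus every site remains regular, and $e_0$ is unchanged.

The proof of (b) now applies for every $\theta$. The doubled ground state is simple, with gap at least $1/(16w^2)$ and energy $e_0+O(\delta)$. Its projection $\widehat P(\theta)$ is within $O(\delta)$ of the projection $P^U(\theta)$ onto $U(\theta)\Omega$.

Both projections have first and second derivatives of size $O(1)$. For $\widehat P$ this follows from the gap. For $P^U$ it holds because there are at most $L_k|\mathbb T|$ gates. Interpolation gives
$$\partial_j\widehat P-\partial_jP^U=O(\delta^{1/2}).$$

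*The curvature of $P^U$ vanishes.* This is related to the observation of [KF]. By the product rule, $\langle\Omega,U(\theta)^*\partial_jU(\theta)\Omega\rangle$ is a sum with one term per gate. Each term has the form $\langle\Omega,A(\theta)\Omega\rangle$, where $A$ is neutral, independent of $\theta$, and of diameter at most $3L_k$. Such a term does not depend on $\theta$, because $\Omega$ is an eigenvector of $Q$. The Berry connection is therefore constant, and its curvature is zero.

The curvature of $\widehat P$ is the sum of the physical and auxiliary curvatures. The auxiliary ground state is the Slater determinant with projection $1-p_{\mathbb T}(\theta)$. Hence
$$\sigma_L=\sigma_L^0+O(\delta^{1/2}),\qquad\sigma_L^0=2\pi i\operatorname{tr}p_{\mathbb T}[\partial_1p_{\mathbb T},\partial_2p_{\mathbb T}]\big|_{\theta=0}.\tag{15}$$

*The free conductance.* Call a quantity negligible if, for some $c>0$, it is at most $e^{-cL}$ outside an event of probability $e^{-cL}$. Integrating over the left rectangle of $\mathcal C$, put
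$$\mathcal I(A)=\frac1{2\pi i}\oint G_{\mathbb T}(z)AG_{\mathbb T}(z)\,dz .$$
On the torus let $\Lambda_j=1(0\le x_j<L/2)$. Then
$$\partial_jp_{\mathbb T}=\mathcal I(\partial_jh_{\mathbb T}),\qquad i[\Lambda_j,p_{\mathbb T}]=\mathcal I(i[\Lambda_j,h_{\mathbb T}]).$$
The operator $\partial_jh_{\mathbb T}$ is supported near the line $x_j=0$. It differs from $i[\Lambda_j,h_{\mathbb T}]$ only near the line $x_j=L/2$.

Let $A$ be bounded and supported near a line. By Lemma 6 and Wegner's estimate, $\mathcal I(A)(m,m')$ is negligible unless both modes are within $L/20$ of that line. So, up to a negligible error, $\partial_jp_{\mathbb T}$ is the compression of $i[\Lambda_j,p_{\mathbb T}]$ to the strip $|x_j|\le L/10$.

Entries of $p_{\mathbb T}$ at distance at least $L/100$ are also negligible. In the trace defining $\sigma_L^0$, only triples of modes in $B(0,L/20)$ therefore matter. On that ball $p_{\mathbb T}-p$ is negligible, by Lemma 6. The same triples give all but a negligible part of the trace defining $\mathrm{Ch}$, because (L) implies $\mathbb E|p(m,m')|\le Ce^{-c|m-m'|}$ [AG]. Thus $\sigma_L^0-\mathrm{Ch}$ is negligible, and (15) proves quantization.

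*Flux dependence of the energy.* The doubled ground energy varies by $O(\delta)$, so it remains to treat the auxiliary energy. That energy equals
$$-\tfrac12\operatorname{tr}(h_{\mathbb T}(\theta)-\mu)-\tfrac12\operatorname{tr}|h_{\mathbb T}(\theta)-\mu|,$$
and the first trace is constant.

Let $S$ be $\operatorname{sgn}(h_{\mathbb T}-\mu)$ truncated to range $L/100$. The truncation error is negligible, and hence so is $S^2-1$. Twisting only changes the phases of the entries of $S^2-1$. Therefore $\|S(\theta)\|\le1+e^{-cL}$ for all $\theta$.

Let $A$ be $|h_{\mathbb T}-\mu|^{1/2}$ truncated to the same range. Cauchy's formula and Lemma 6 show that this truncation error is negligible too. The entries of $h_{\mathbb T}-\mu-ASA$ are then negligible, before and after twisting. Up to negligible errors,
$$\operatorname{tr}S(\theta)(h_{\mathbb T}(\theta)-\mu)\le\operatorname{tr}|h_{\mathbb T}(\theta)-\mu|\le\operatorname{tr}A(\theta)^2 .$$
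The two outer traces do not depend on $\theta$, and they agree up to a negligible error. This completes (c).

### Part (d)

As a function of $\mu$, the ground energy is concave, and minus the particle number of any ground state is a supergradient. The interacting and free ground energies differ by at most $C\lambda L^d$ for every real $\mu$. Let $N_0(\mu)=\operatorname{tr}p_{\mathbb T}$. Comparing difference quotients with step $\sqrt\lambda$ gives
$$N_0(\mu-\sqrt\lambda)-C\sqrt\lambda\,L^d\le\langle\hat N\rangle\le N_0(\mu+\sqrt\lambda)+C\sqrt\lambda\,L^d .$$
Take expectations and use Wegner's estimate. Theorem 1 is proved. ∎

### Theorem 2

Omit (G4) and Lemma 9, and replace $S_O$ by $O$ in (G5). Lemma 10 then ends at (12), which already contradicts (G5). Each $O\in\mathcal B_X$ now has its own coefficient, so the proof of Lemma 11 bounds the probability that (G5) fails directly. No parameters need to be excluded. Property (8) still gives independence for distant sites, and the rest of the proof is unchanged. ∎
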